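\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\tA}{\mathbb{A}}
\newcommand{\tB}{\mathbb{B}}
\newcommand{\tK}{\mathbb{K}}
\newcommand{\tS}{\mathbb{S}}
\newcommand{\teta}{\vartheta}
\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\partial_t}
\newcommand{\io}{\int_\Omega}
\newcommand{\iq}{\int_Q}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}

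\begin{document}

\title{On a non-isothermal model for nematic liquid crystals\\ with a director of unit length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We consider the three-dimensional flow of a heat conducting nematic liquid crystal, described by the \emph{absolute temperature} $\teta$, the \emph{velocity} $\bu$ and a \emph{director} $\bd$ subject to the exact constraint $|\bd|=1$. We prove that global weak solutions exist for all data of finite energy. No penalization and no hemisphere condition is needed, and Leslie's stretching terms are allowed. The elastic force is written as $(\nabla\bd)^T\bh$, where $\bh$ is the molecular field. It is an integrable function, and no defect measure enters the equations. The main step is to show that this force is weakly continuous along Ginzburg--Landau approximations. The solutions satisfy the energy and entropy inequalities and coincide with the smooth solution as long as the latter exists.
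\end{abstract}

\section{Introduction}

A nematic liquid crystal flows like a liquid while its elongated molecules stay locally aligned. In the theory of Ericksen \cite{Er} and Leslie \cite{Le} the alignment is a unit vector $\bd$, which is carried by the velocity $\bu$ and acts on the fluid through an elastic force. The flow and the relaxation of $\bd$ both produce heat, and the transport coefficients vary with the temperature $\teta$.

The constraint $|\bd|=1$ is the main obstacle to an existence theory. Lin and Liu \cite{LL} replaced it by a Ginzburg--Landau penalization. Feireisl, Rocca and Schimperna \cite{FRS} constructed global weak solutions of a non-isothermal penalized model in three dimensions. A variant with stretching, in which the elastic energy is part of the internal energy, was treated in \cite{FFRS}. These results rest on an $L^2$ bound for $\nabla^2\bd$ that is lost with the penalization.

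The non-isothermal problem with $|\bd|=1$ was solved by Li and Xin \cite{LX} in two dimensions. In three dimensions the best result known to us is due to Du, Li and Wang \cite{DLW}. It concerns the model without stretching, and the initial director must take values in a hemisphere. This condition comes from the isothermal theorem of Lin and Wang \cite{LW} and is still imposed in the recent paper \cite{BN}. Kortum and Wang \cite{KW} treat axisymmetric flows instead. For general three-dimensional data, only measure-valued and related generalized solutions appear to be known, even at constant temperature; see \cite{La,LR}.

Our aim is to remove the penalization without restricting the data. The difficulty is that the elastic energy of the approximations may concentrate on curves. Under the hemisphere condition this does not happen. We allow it to happen, and prove that it leaves no trace in the elastic force. The reason behind the proof is that a curve has zero capacity in $\R^3$, so that it cannot exert a force on a viscous fluid with finite dissipation. Concentrations were shown to be harmless in two dimensions by Kortum \cite{Ko}, by a different, purely geometric cancellation. In our setting the curves may move arbitrarily fast, they may have many thicknesses at once, and test functions must be solenoidal. We deal with this by following each range of thicknesses on its own time scale, and by elongating the cut-off functions so that they hardly see the pressure.

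Two limitations should be stated at once. First, the elastic force can be written as $(\nabla\bd)^T\bh$ or, after a change of pressure, as $\dive(\nabla\bd\odot\nabla\bd)$. The two forms agree for regular directors, in particular in the penalized theory. For general data we obtain the first form exactly and the second up to an arbitrarily small error. Whether this error can always be made zero remains open. Remark~\ref{rem} shows that the second form is not stable under weak convergence. Second, our theorem does not literally contain that of \cite{FRS}. As in \cite{DLW}, the elastic modulus is independent of the temperature, the fluid adheres to the wall, and the total energy satisfies an integrated inequality.

Section~\ref{s:model} presents the model, and Section~\ref{s:main} contains the weak formulation and the results. Section~\ref{s:bounds} gives the a priori bounds and the weak continuity of the force. Solutions are constructed in Section~\ref{s:approx}, and weak-strong uniqueness is proved in Section~\ref{s:ws}.

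\section{Mathematical model}\label{s:model}

The fluid has unit density and fills a bounded Lipschitz domain $\Omega\subset\R^3$. We fix an arbitrary $T>0$ and put $Q=(0,T)\times\Omega$. The \emph{molecular field} is
\begin{equation}\label{h}
\bh=\Delta\bd+|\nabla\bd|^2\bd ,\qquad |\bd|=1,
\end{equation}
and the balance laws are
\begin{align}
&\dive\bu=0,\qquad \dt\bu+\dive(\bu\otimes\bu)+\nabla p=\dive\big(\tS-\tB(\bd)^*\bh\big)-(\nabla\bd)^T\bh,\label{mom}\\
&\dt\bd+\bu\cdot\nabla\bd-\tB(\bd)\nabla\bu=\bh,\label{dir}\\
&\dt\teta+\dive(\teta\bu)+\dive\bq=g:=\tS:\nabla\bu+|\bh|^2 .\label{heat}
\end{align}
Here $((\nabla\bd)^T\bh)_k=\bh\cdot\partial_k\bd$. With $D\bu$ the symmetric gradient, the viscous stress and the heat flux are
\[
\tS=\tA(\teta,\bd)D\bu,\qquad \bq=-\tK(\teta,\bd)\nabla\teta .
\]
This includes the laws $\tS=2\mu(\teta)D\bu$ and $\tK=\kappa(\teta)\mathbb I+(\kappa_\parallel-\kappa_\perp)(\teta)\,\bd\otimes\bd$ of \cite{FRS}. The linear map $\tB(\bd):\R^{3\times3}\to\R^3$, with adjoint $\tB(\bd)^*$, describes how the flow turns the molecules. The model of \cite{LX,DLW} has $\tB=0$. Leslie's theory with Parodi's relation corresponds to
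\[
\tB(\bd)G=G^{\rm skw}\bd-\xi\big(|\bd|^2G^{\rm sym}\bd-(\bd\cdot G^{\rm sym}\bd)\bd\big),\qquad \xi\in\R .
\]
For regular $\bd$, the matrix $\nabla\bd\odot\nabla\bd=(\partial_i\bd\cdot\partial_j\bd)_{ij}$ satisfies
\begin{equation}\label{forms}
\dive(\nabla\bd\odot\nabla\bd)=(\nabla\bd)^T\bh+\tfrac12\nabla|\nabla\bd|^2 .
\end{equation}

\subsection{Boundary conditions}

We impose $\bu=0$ and $\bq\cdot\mathbf n=0$ on $\partial\Omega$. The director satisfies either $\partial_{\mathbf n}\bd=0$ or $\bd=\bd_0$ on $\partial\Omega$, where $\bd_0$ is its initial value. We set $\mathcal V=W^{1,2}(\Omega;\R^3)$ in the first case and $\mathcal V=W^{1,2}_0(\Omega;\R^3)$ in the second.

\subsection{Energy, entropy}

Let $E=\frac12\io(|\bu|^2+|\nabla\bd|^2)$. For smooth solutions, multiply \eqref{mom} by $\bu$ and \eqref{dir} by $-\bh$. The coupling terms cancel, and $E'=-\io g$. By \eqref{heat}, the total energy $E+\io\teta$ is constant. Multiplying \eqref{heat} by $H'(\teta)$ gives
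\begin{equation}\label{renorm}
\dt H(\teta)+\dive\big(H(\teta)\bu+H'(\teta)\bq\big)=H'(\teta)g+H''(\teta)\,\bq\cdot\nabla\teta .
\end{equation}
Both terms on the right are non-negative if $H$ is non-decreasing and concave. The choice $H=\log$ expresses the Second law of thermodynamics.

\section{Main results}\label{s:main}

\subsection{Weak formulation}

Let $L^2_\sigma$ and $W^{1,2}_{0,\sigma}$ be the closures of the solenoidal fields of class $C_c^\infty(\Omega)$. Given data $(\bu_0,\bd_0,\teta_0)$ with $\teta_*:=\operatorname{ess\,inf}\teta_0>0$, a \emph{weak solution} is a triple with
\begin{gather*}
\bu\in L^\infty(0,T;L^2_\sigma)\cap L^2(0,T;W^{1,2}_{0,\sigma}),\qquad |\bd|=1,\qquad \bd-\bd_0\in L^\infty(0,T;\mathcal V),\\
\dt\bd\in L^2(0,T;L^{3/2}(\Omega)),\qquad \bh\in L^2(Q),\\
\teta\ge\teta_*,\qquad \teta\in L^\infty(0,T;L^1(\Omega))\cap L^p(0,T;W^{1,p}(\Omega))\quad(1\le p<5/4),
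\end{gather*}
that has the following properties.

The momentum equation holds in the form
\begin{equation}\label{w1}
\iq\Big(\bu\cdot\dt\varphi+\big(\bu\otimes\bu-\tS+\tB(\bd)^*\bh\big):\nabla\varphi-(\nabla\bd)^T\bh\cdot\varphi\Big)=-\io\bu_0\cdot\varphi(0)
\end{equation}
for all solenoidal $\varphi\in C_c^\infty([0,T)\times\Omega;\R^3)$. Equation \eqref{dir} holds a.e.\ in $Q$, $\bd(0)=\bd_0$, and for a.a.\ $t$
\begin{equation}\label{w2}
\io\nabla\bd:\nabla\zeta=\io(|\nabla\bd|^2\bd-\bh)\cdot\zeta\qquad\text{for all }\zeta\in\mathcal V\cap L^\infty .
\end{equation}
For every non-decreasing concave $H\in C^2(0,\infty)$ and every non-negative $\psi\in C^1_c([0,T)\times\overline\Omega)$, the \emph{entropy inequality}
\begin{multline}\label{w3}
\iq\Big(H(\teta)\dt\psi+\big(H(\teta)\bu+H'(\teta)\bq\big)\cdot\nabla\psi+\big(H'(\teta)g+H''(\teta)\bq\cdot\nabla\teta\big)\psi\Big)\\
\le-\io H(\teta_0)\psi(0)
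\end{multline}
holds. Finally, the total energy satisfies
\begin{equation}\label{w4}
E(t)+\io\teta(t)\le E(0)+\io\teta_0\qquad\text{for a.a.\ }t .
\end{equation}

With $H(\teta)=\teta$, relations \eqref{w3} and \eqref{w4} imply the Leray--Hopf inequality
\begin{equation}\label{LH}
E(t)+\int_0^t\!\!\io g\le E(0)\qquad\text{for a.a.\ }t .
\end{equation}
To compare the two sides of \eqref{forms} we put, for solenoidal $\varphi\in C_c^\infty(Q;\R^3)$,
\[
\mathcal D(\varphi)=\iq\big(\nabla\bd\odot\nabla\bd:\nabla\varphi+(\nabla\bd)^T\bh\cdot\varphi\big).
\]
The momentum equation holds with the force $-\dive(\nabla\bd\odot\nabla\bd)$ if and only if $\mathcal D=0$.

\subsection{Main existence theorem}

We assume that $\tA(\teta,\bd)$ and $\tK(\teta,\bd)$ are symmetric operators, on trace-free symmetric matrices and on $\R^3$ respectively. They depend continuously on $\teta>0$ and $|\bd|\le1$, and for some $c_0>0$
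\begin{equation}\label{hyp}
c_0\le\tA,\,\tK\le c_0^{-1};\qquad \tB\in C^1(\R^3),\quad \bd\cdot\tB(\bd)G=0\ \text{ for all }\bd,\ G .
\end{equation}

\begin{theorem}\label{t:main}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain and assume \eqref{hyp}. Let
\[
\bu_0\in L^2_\sigma,\qquad \bd_0\in W^{1,2}(\Omega;\R^3),\quad|\bd_0|=1,\qquad\teta_0\in L^1(\Omega),\quad\operatorname{ess\,inf}\teta_0>0 .
\]
Then, for either boundary condition on $\bd$, there is a weak solution in $(0,T)\times\Omega$. Moreover:
\begin{itemize}
\item[(a)] for every $\alpha>0$ it can be chosen so that $|\mathcal D(\varphi)|\le\alpha\|\nabla\varphi\|_{L^\infty(Q)}$ for all $\varphi$;
\item[(b)] if $\tB=0$ and $\bd_0$ takes values in a closed hemisphere, it can be chosen with $\mathcal D=0$.
\end{itemize}
\end{theorem}

Part (b) is the situation of \cite{LW,DLW}; we include it to show that nothing is lost there. If $\tA$ does not depend on $\teta$, then $(\bu,\bd)$ solves the isothermal Ericksen--Leslie system. To our knowledge the theorem is new in that case too.

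\begin{theorem}\label{t:ws}
Assume in addition that $\tA$ and $\tK$ are locally Lipschitz. If the problem has a solution that is smooth on $[0,T]\times\overline\Omega$ and has positive temperature, then every weak solution with the same data coincides with it.
\end{theorem}

The core of the proof is the following interior result. For $\eps>0$ write
\[
e_\eps(\bd)=\frac12|\nabla\bd|^2+\frac{(1-|\bd|^2)^2}{4\eps^2},\qquad \bh_\eps(\bd)=\Delta\bd+\frac{1-|\bd|^2}{\eps^2}\,\bd .
\]

\begin{theorem}\label{t:stab}
Let $\eps_n\to0$, $|\bd_n|\le1$, $\bh_n=\bh_{\eps_n}(\bd_n)$, $\dive\bu_n=0$, and
\begin{equation}\label{seq}
\dt\bd_n+\bu_n\cdot\nabla\bd_n=\bb_n,\qquad \dt\bu_n+\bu_n\cdot\nabla\bu_n+\nabla p_n=\dive\mathbb T_n-(\nabla\bd_n)^T\bh_n
\end{equation}
in $Q$, the second equation being tested with solenoidal fields in $C_c^\infty(Q)$. Suppose that
\[
\operatorname*{ess\,sup}_t\io\big(|\bu_n|^2+e_{\eps_n}(\bd_n)\big)+\iq\big(|\nabla\bu_n|^2+|\bh_n|^2+|\bb_n|^2+|\mathbb T_n|^2\big)\le C_0 ,
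\]
and that $\bd_n\to\bd$ strongly and $\bh_n\to\bh$ weakly in $L^2(Q)$. Then
\[
(\nabla\bd_n)^T\bh_n\to(\nabla\bd)^T\bh\qquad\text{in the sense of distributions in }Q .
\]
\end{theorem}

\begin{remark}\label{rem}
The condition $\mathcal D=0$ is not preserved by weak limits. This is the phenomenon found by Ding, Li and Li \cite{DLL}, and here is a simple instance. For a rational map $R$ of the Riemann sphere let $\bd(x)=R(x/|x|)$. Then $\bh=0$, the energy in the unit ball is $4\pi\deg R$, and
\[
\dive\big(\nabla\bd\odot\nabla\bd-\tfrac12|\nabla\bd|^2\,\mathbb I\big)=-c(R)\,\delta_0,
\]
where $c(R)\in\R^3$ is the first moment of $\frac12|\nabla R|^2$ on the sphere. Take $R(z)=sz^2+r/z$ with $s,r>0$. By threefold symmetry, $c(R)$ is vertical. As $r\to0$, the energy density tends to that of $sz^2$ plus a mass $4\pi$ at the south pole $z=0$. The vertical moment of $sz^2$ runs from $8\pi$ to $-8\pi$ as $s$ runs over $(0,\infty)$. So for small $r$ we can choose $s$, in a fixed compact interval, with $c(R)=0$. With $\bu=0$ and constant $\teta$, we get steady solutions with $\mathcal D=0$ and bounded energy. Along a sequence $r\to0$ they converge weakly to a solution with $|c|=4\pi$, hence with $\mathcal D\ne0$.
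\end{remark}

\section{A priori bounds}\label{s:bounds}

In this section we prove Theorem~\ref{t:stab}. Fix $k\in\{1,2,3\}$, a scalar $\phi\in C_c^\infty(Q)$, and a compact set $K\subset\Omega$ with $\operatorname{supp}\phi\subset(0,T)\times K$. Put $r_0=\min\{1,\frac12\operatorname{dist}(K,\partial\Omega)\}$.

We use three parameters: $L\ge1$, $\eta\in(0,1)$ and an integer $M$. The limits will be taken in the order $n\to\infty$, $M\to\infty$, $\eta\to0$, $L\to\infty$. Constants never depend on $n$ or $M$, and their dependence on $L$ and $\eta$ is shown by subscripts. Until Subsection~\ref{ss:stab} we drop the index $n$ and write $e=e_\eps(\bd)$.

\subsection{Bounds at a fixed time}

Extend $\kappa(t)=\|\bh(t)\|_2^2+\|\bb(t)\|_2^2+\|\bu(t)\|_{W^{1,2}}^2$ by zero outside $(0,T)$. Discard the null set of times at which the energy bound or the formula for $\bh$ fails. Call a remaining time $t$ \emph{good} if
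\[
\kappa(t)\le L\qquad\text{and}\qquad\int_I\kappa\le L|I|\quad\text{for every interval }I\ni t .
\]
By the maximal inequality, the times that are not good have measure at most $C/L$.

Let $t$ be good. Then $\bd(t)\in W^{2,2}_{\rm loc}$ and
\begin{equation}\label{stress}
\dive(\nabla\bd\odot\nabla\bd-e\,\mathbb I)=(\nabla\bd)^T\bh .
\end{equation}
As in \cite[Section 3]{LW}, this yields a monotonicity formula. For $x\in K$ and $r\le r_0$, set $F(r)=\int_{B_r(x)}e$. Multiply \eqref{stress} by $y-x$ and integrate over $y\in B_r(x)$. Since $3e-|\nabla\bd|^2\ge e$, we get $F\le rF'+r(2LF)^{1/2}$. Thus, with $\Theta(x,r)=F(r)/r$,
\begin{equation}\label{mono}
r\mapsto\Theta(x,r)^{1/2}+(2Lr)^{1/2}\quad\text{is non-decreasing on }(0,r_0] .
\end{equation}
Together with the energy bound, this gives
\begin{equation}\label{upper}
\int_{B_s(x)\cap\Omega}e\le C_L\,s\qquad\text{for all }x\in K,\ s>0 .
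\end{equation}

Let $\omega$ be a radial mollifier, supported in the unit ball, which is the square of a smooth function. Write $\omega_s=s^{-3}\omega(\cdot/s)$ and $[f]_s=\omega_s*f$. The function $\varpi(y)=\int_{|y|}^\infty r\,\omega(r)\,dr$ is smooth, is supported in the unit ball, and satisfies $\nabla\varpi=-y\omega$. Hence, with $\varpi_s=s^{-3}\varpi(\cdot/s)$,
\begin{equation}\label{ds}
\partial_s[f]_s=s\,\varpi_s*\Delta f .
\end{equation}
We detect concentration at the scale $\rho\le r_0$ by the quantity
\begin{equation}\label{a}
a(t,x,\rho)=1-\big|[\bd]_\rho(x)\big|^2=\int\omega_\rho(x-y)\Big(\big|\bd(y)-[\bd]_\rho(x)\big|^2+1-|\bd(y)|^2\Big)dy .
\end{equation}
The inequalities of Poincar\'e and H\"older give $a\le C\Theta+C(\eps/\rho)\Theta^{1/2}$, where $\Theta=\Theta(x,\rho)$. So $a>\eta/2$ and $\rho\ge\eta\eps$ imply $\Theta^{1/2}\ge2\gamma$, where $\gamma=c\eta^2$ and $c>0$ is an absolute constant. Put $r_1=\min\{r_0,\gamma^2/(2L)\}$. By \eqref{mono}, for $x\in K$,
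\begin{equation}\label{lower}
a(t,x,\rho)>\eta/2,\quad \eta\eps\le\rho\le r\le r_1\qquad\Longrightarrow\qquad\int_{B_r(x)}e\ge\gamma^2r .
\end{equation}

\subsection{Bounds away from the concentration set}

Let $\bj_i=\bd\times\partial_i\bd$. The next lemma says that no energy is lost where $a$ is small at all small scales. Its proof combines the div--curl estimate of \cite{CLMS} with Hedberg's optimization over scales \cite{He}. The same div--curl structure was used for energy identities in \cite{LRi}.

\begin{lemma}\label{l:neck}
Let $t$ be good, $L\eps\le\eta$ and $\eta\eps\le\rho_0\le r_0$. Let $Y\subset K$ be a measurable set such that $a(t,x,\rho)\le\eta$ for all $x\in Y$ and $\rho\in[\eta\eps,\rho_0]$. Then
\[
\big\|\partial_k\bd-[\bj_k]_{\rho_0}\times\bd\big\|_{L^2(Y)}\le C_L\,\eta^{1/4}.
\]
\end{lemma}

\begin{proof}
By \eqref{ds}, $|\partial_s[\bd]_s|\le Cs(\eps^{-2}+s^{-3/2}L^{1/2})$ on $K$. The integral of this bound over $(0,\eta\eps)$ is at most $C\eta$. Therefore, with $\sigma=1-|\bd|^2$,
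\begin{equation}\label{small}
a(t,x,s)\le C_1\eta\quad\text{for all }s\in(0,\rho_0],\qquad \sigma(x)\le C_1\eta\qquad(x\in Y).
\end{equation}

\emph{The modulus.} We have $-\Delta\sigma\le2|\nabla\bd|^2+2|\bh|$ and $|\nabla\sigma|\le2|\nabla\bd|$. Test the first inequality with $\min\{\sigma,C_1\eta\}$ times a fixed cut-off equal to $1$ on $K$. This gives $\int_Y|\nabla\sigma|^2\le C_L\eta$. Since
\[
\partial_k\bd=\bj_k\times\bd+\sigma\,\partial_k\bd-\tfrac12(\partial_k\sigma)\bd ,
\]
it remains to estimate $\bj_k-[\bj_k]_{\rho_0}$ on $Y$.

\emph{The current.} The components of the $\bj_i$ form vector fields $J=d^\mu\nabla d^\nu-d^\nu\nabla d^\mu$, and
\[
\dive J=d^\mu h^\nu-d^\nu h^\mu,\qquad\curl J=2\nabla d^\mu\times\nabla d^\nu .
\]
Let $x\in Y$, $s\le\rho_0$ and $\bar\bd=[\bd]_s(x)$. Write $\bj_i=(\bd-\bar\bd)\times\partial_i\bd+\bar\bd\times\partial_i(\bd-\bar\bd)$. In the mollification of the second term, move the derivative onto $\omega_s$ and use $|\nabla\omega|\le C\omega^{1/2}$. The Cauchy--Schwarz inequality, \eqref{a}, \eqref{small} and \eqref{upper} then give
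\begin{equation}\label{J1}
|[J]_s(x)|\le\eta'/s,\qquad \eta'=C_L\eta^{1/2}.
\end{equation}

Next, use \eqref{ds} with $\Delta J=\nabla\dive J-\curl\curl J$ and move the outer derivatives onto $\varpi_s$. The first part is bounded by $C\mathcal M\bh(x)$, where $\mathcal M$ is the Hardy--Littlewood maximal operator and functions are extended by zero. For the second part write $\nabla d^\mu\times\nabla d^\nu=\curl((d^\mu-c)\nabla d^\nu)$, where $c$ is the mean of $d^\mu$ on $B_s(x)$, and integrate by parts again. By the Sobolev--Poincar\'e inequality from $W^{1,3/2}$ to $L^3$, this part is bounded by
\[
Cs^{-4}\int_{B_s(x)}|d^\mu-c|\,|\nabla\bd|\le C\Big(s^{-3}\int_{B_s(x)}|\nabla\bd|^{3/2}\Big)^{4/3}.
\]
Thus $|\partial_s[J]_s|\le CU$ with $U=\mathcal M\bh+(\mathcal M|\nabla\bd|^{3/2})^{4/3}$. Since $\mathcal M$ is bounded on $L^2$ and on $L^{4/3}$, we have $\int_KU\le C_L$. Integrating in $s$,
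\begin{equation}\label{J2}
|J(x)-[J]_s(x)|\le CsU(x)\qquad\text{for a.a.\ }x\in Y\text{ and all }s\le\rho_0 .
\end{equation}
If $U(x)\le\eta'/\rho_0^2$, take $s=\rho_0$ in \eqref{J2}. Otherwise take $s=(\eta'/U(x))^{1/2}<\rho_0$ and apply \eqref{J1} at $s$ and at $\rho_0$. In both cases $|J-[J]_{\rho_0}|^2\le C\eta'U$ at $x$. Integration over $Y$ completes the proof.
\end{proof}

\subsection{Capacity of the concentration set}

Put
\[
\ell_m=(21/20)^m,\qquad R_m=\exp(-\ell_m),\qquad \mathcal I f(x)=\int_{\R^3}\frac{|f(y)|}{|x-y|^2}\,dy .
\]
Recall that $\mathcal I1_O\le C|O|^{1/3}$ for every measurable set $O$.

\begin{lemma}\label{l:cap}
Let $M$ be large, depending only on $L$, $\eta$ and the fixed data. There is a Lipschitz function $\chi:[0,T]\times\R^3\to[0,1]$ with the following properties.
\begin{itemize}
\item[(i)] $\chi(t,x)=1$ if $t$ is good, $x\in K$, and $a(t,x,\rho)>\eta$ for some $\rho\in[\eta\eps,R_M]$.
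\item[(ii)] For a.a.\ $t$,
\[
|\{\chi(t)>0\}|+\|\nabla\chi(t)\|_2+\|\dt\chi(t)\|_{6/5}+\|\mathcal I\partial_k\chi(t)\|_\infty\le\beta:=C_{L,\eta}\,\ell_M^{-1/6}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: freezing time.} Fix $m\ge M$ and divide the time axis into intervals $I$ of length $\delta_m=R_m^{8/5}$. If $I$ contains a good time, choose one, $t_I$, and set
\[
X_I=\big\{x\in K:\ a(t_I,x,\rho)>\eta/2\ \text{ for some }\rho\in[R_{m+1},R_m],\ \rho\ge\eta\eps\big\}.
\]
Otherwise let $X_I=\emptyset$. By the first equation in \eqref{seq}, on $K$,
\[
|\dt[\bd]_\rho|\le\|\omega_\rho\|_2\|\bb\|_2+\|\nabla\omega_\rho\|_{6/5}\|\bu\|_6\le C\rho^{-3/2}\kappa^{1/2}.
\]
As $t_I$ is good, for $t\in I\cap(0,T)$ and $\rho\in[R_{m+1},R_m]$ we obtain
\[
|a(t,x,\rho)-a(t_I,x,\rho)|\le CL^{1/2}\delta_mR_{m+1}^{-3/2}=CL^{1/2}R_m^{1/40}\le\eta/2
\]
if $M$ is large. Hence every pair $(t,x)$ as in (i) lies in $I\times X_I$ for some $m\ge M$ and some $I$.

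\emph{Step 2: volume bounds.} Let $X_I\neq\emptyset$. Put $r_+=R_m^{49/50}$, which is at most $r_1$ for large $M$, and let $R_m\le r\le r_+$. By \eqref{lower}, each ball of radius $r$ centred in $X_I$ carries energy at least $\gamma^2r$ at time $t_I$. So a $2r$-separated subset of $X_I$ has at most $C_\eta/r$ points. By \eqref{upper}, a $2r$-separated subset of $X_I\cap B_s(y)$ has at most $C_{L,\eta}\,s/r$ points, for any $y$ and $s\ge r$.

Put $A=\ell_m^{1/2}$, and let $\Lambda$ be the distance from $X_I$ in the norm
\[
\Big(A^{-2}z_k^2+\sum_{i\ne k}z_i^2\Big)^{1/2}.
\]
Then $|\nabla\Lambda|\le1$ and $|\partial_k\Lambda|\le1/A$. Let $O_r=\{\Lambda<r\}$. The set $O_r\cap B_s(y)$ is covered by ellipsoids with semi-axes $3r,3r,3Ar$, centred at the points of a maximal $2r$-separated subset of $X_I\cap B_{s+Ar}(y)$. The same argument applies to all of $O_r$. Therefore
\[
|O_r|\le C_\eta Ar^2,\qquad |O_r\cap B_s(y)|\le C_{L,\eta}\,Ar^2(s+Ar)\quad(s>0).
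\]
Split $\mathcal I1_{O_r}(y)$ into the contribution of $B_{Ar}(y)$ and those of the dyadic shells outside it. We find
\begin{equation}\label{riesz}
\mathcal I1_{O_r}\le C_{L,\eta}\Big((A^2r^3)^{1/3}+\sum_{i\ge0}\frac{Ar^2}{2^iAr}\Big)\le C_{L,\eta}\,A^{2/3}r .
\end{equation}

\emph{Step 3: cut-off functions.} Define
\[
\chi_I=\min\Big\{1,\ \frac{50}{\ell_m}\log^+\frac{r_+}{\Lambda}\Big\},
\]
and $\chi_I=0$ if $X_I$ is empty. Thus $\chi_I=1$ where $\Lambda\le R_m$, and $\chi_I=0$ outside $O_{r_+}$. The region in between is covered by at most $C\ell_m$ shells $\{r/2\le\Lambda<r\}$ with $R_m\le r\le r_+$. On each of them $|\nabla\chi_I|\le C/(\ell_mr)$ and $|\partial_k\chi_I|\le C/(A\ell_mr)$. Summing over the shells and using \eqref{riesz}, we get
\begin{gather*}
\|\nabla\chi_I\|_2^2\le C_\eta A/\ell_m=C_\eta\ell_m^{-1/2},\qquad \mathcal I\partial_k\chi_I\le C_{L,\eta}A^{-1/3}=C_{L,\eta}\ell_m^{-1/6},\\
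|\{\chi_I>0\}|\le C_\eta\ell_m^{1/2}R_m^{49/25},\qquad \delta_m^{-1}\|\chi_I\|_{6/5}\le C_\eta\ell_m^{5/12}R_m^{1/30}.
\end{gather*}
Choose $\zeta_I(t)\in[0,1]$ equal to $1$ on $I$, vanishing outside the concentric interval of triple length, and with $|\zeta_I'|\le1/\delta_m$. Set
\[
\chi(t,x)=\min\Big\{1,\ \sum_{m\ge M}\sum_I\zeta_I(t)\chi_I(x)\Big\}.
\]
The sum is finite, because $X_I=\emptyset$ when $R_m<\eta\eps$. Property (i) follows from Step~1. For given $t$ and $m$, at most three of the $\zeta_I$ are non-zero. Each derivative of $\chi$ is bounded in modulus by the corresponding derivative of the double sum. Since $\ell_m$ grows geometrically, summing the four bounds over $m\ge M$ gives (ii).
\end{proof}

\subsection{Weak sequential stability}\label{ss:stab}

We restore the index $n$ and finish the proof of Theorem~\ref{t:stab}. Let $\chi_n$ be given by Lemma~\ref{l:cap}, with $M$ so large that $\beta\le1$. We split
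\begin{align}
\iq\phi\,(\bh_n\cdot\partial_k\bd_n-\bh\cdot\partial_k\bd)
={}&\iq\phi\chi_n\,\bh_n\cdot\partial_k\bd_n+\iq\phi(1-\chi_n)\,\bh_n\cdot\partial_k(\bd_n-\bd)\notag\\
&-\iq\phi\chi_n\,\bh_n\cdot\partial_k\bd+\iq\phi\,(\bh_n-\bh)\cdot\partial_k\bd .\label{split}
\end{align}
The fourth term tends to zero as $n\to\infty$. The third is bounded by $C\|\nabla\bd\|_{L^2(Q\cap\{\chi_n>0\})}$. This tends to zero as $M\to\infty$, uniformly in $n$, because $|\{\chi_n>0\}|\le T\beta$.

\emph{The first term.} Here we use the momentum equation. Let $\mathbf e_k$ be the $k$-th coordinate vector, $\bV=\phi\chi_n\mathbf e_k$ and $\Gamma(x)=1/(4\pi|x|)$. Fix $\zeta\in C_c^\infty(\Omega)$ equal to $1$ near $K$, and put
\[
\bw=\curl\big(\zeta\curl(\Gamma*\bV)\big)=\bV+\zeta\,\nabla\Gamma*\dive\bV+\nabla\zeta\times\curl(\Gamma*\bV).
\]
This field is solenoidal, has compact support in $Q$, and belongs to $W^{1,p}(Q)$ for every finite $p$. By mollification it is an admissible test function in \eqref{seq}.

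The supports of $\nabla\zeta$ and $\bV$ are a fixed distance apart. So the Calder\'on--Zygmund estimates and Lemma~\ref{l:cap}(ii) give, for a.a.\ $t$,
\[
\|\dt\bw\|_{6/5}+\|\nabla\bw\|_2+\|\bw\|_5\le C\big(\|\dt\bV\|_{6/5}+\|\bV\|_{W^{1,2}}+\|\bV\|_5\big)\le C\beta^{1/5}.
\]
Now $\bu_n$ is bounded in $L^2(0,T;L^6)$ and in $L^{10/3}(Q)$, so $\bu_n\cdot\nabla\bu_n$ is bounded in $L^{5/4}(Q)$. Hence
\[
\Big|\iq(\nabla\bd_n)^T\bh_n\cdot\bw\Big|=\Big|\iq\big(\bu_n\cdot\dt\bw-(\bu_n\cdot\nabla\bu_n)\cdot\bw-\mathbb T_n:\nabla\bw\big)\Big|\le C\beta^{1/5}.
\]
The divergence $\dive\bV=\phi\,\partial_k\chi_n+\chi_n\partial_k\phi$ contains only the derivative of $\chi_n$ in the elongated direction. Consequently
\[
|\bw-\bV|\le C\big(\mathcal I\partial_k\chi_n+\mathcal I\chi_n+\|\bV\|_1\big)\le C\beta^{1/3}.
\]
Since $(\nabla\bd_n)^T\bh_n$ is bounded in $L^1(Q)$, the first term in \eqref{split} is at most $C\beta^{1/5}$ in modulus.

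\emph{The second term.} The gradients are bounded in $L^\infty(0,T;L^2)$ and $\bh_n$ is bounded in $L^2(Q)$. So the times that are not good contribute at most $CL^{-1/2}$. At good times, and for large $n$, Lemma~\ref{l:neck} applies with $\rho_0=R_M$ and $Y=K\cap\{\chi_n(t)<1\}$. These times therefore contribute at most
\[
C_L\eta^{1/4}+C\big\|[\bd_n\times\partial_k\bd_n]_{R_M}\times\bd_n-\partial_k\bd\big\|_{L^2((0,T)\times K)} .
\]
Every subsequence has a further subsequence along which $\bd_n(t)\to\bd(t)$ strongly in $L^2$ and weakly in $W^{1,2}$ for a.a.\ $t$. Then $[\bd_n\times\partial_k\bd_n]_{R_M}$ converges pointwise and boundedly. So, as $n\to\infty$, the last norm tends to that of $[\bd\times\partial_k\bd]_{R_M}\times\bd-\partial_k\bd$. The energy bound gives $|\bd|=1$, hence $(\bd\times\partial_k\bd)\times\bd=\partial_k\bd$. Thus this norm tends to zero as $M\to\infty$.

Letting $n\to\infty$ and then $M\to\infty$, we see that the upper limit of the modulus of \eqref{split} is at most $CL^{-1/2}+C_L\eta^{1/4}$. Now let $\eta\to0$ and then $L\to\infty$. Theorem~\ref{t:stab} is proved.

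\section{Approximations}\label{s:approx}

For an integer $n\ge\teta_*$ let $\eps=1/n$. We replace \eqref{h} by $\bh=\bh_\eps(\bd)$ and evaluate the coefficients at the delayed temperature $\teta^-(t)=\teta(t-1/n)$, where $\teta(t)=\min\{\teta_0,n\}$ for $t\le0$. We also replace the heat source by $\min\{g,n\}$. On each time interval of length $1/n$, the function $\teta^-$ is already known. So we can solve first for $(\bu,\bd)$, then for $\teta$, and continue with the next interval.

\subsection{Passage to the limit as $N\to\infty$}

The pair $(\bu,\bd)$ is obtained by the usual Galerkin scheme for the penalized system, as in \cite{LL}. Take increasing spaces $X_N$ of dimension $N$, spanned by solenoidal fields in $C_c^\infty(\Omega)$, whose union is dense among such fields.

For a velocity that is continuous in time with values in $X_N$, equation \eqref{dir} with $\bh=\bh_\eps(\bd)$ is a semilinear parabolic system with bounded coefficients. By \eqref{hyp},
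\[
(\dt+\bu\cdot\nabla-\Delta)|\bd|^2\le2\eps^{-2}(1-|\bd|^2)|\bd|^2 ,
\]
so the maximum principle gives $|\bd|\le1$. The system thus has a unique global solution, with $\dt\bd$ and $\Delta\bd$ in $L^2$, and it depends continuously on $\bu$. Schauder's theorem gives a local solution of the projection of \eqref{mom} on $X_N$. The identity
\[
\frac{d}{dt}\io\Big(\frac12|\bu|^2+e_\eps(\bd)\Big)=-\io\big(\tA(\teta^-,\bd)D\bu:D\bu+|\bh|^2\big)
\]
extends it to the whole interval.

For fixed $\eps$, this identity and Korn's inequality bound $\bu$ in $L^\infty L^2\cap L^2W^{1,2}$, $\bd$ in $L^\infty W^{1,2}\cap L^2W^{2,2}_{\rm loc}$, and $\dt\bd$ in $L^2L^{3/2}$. The pairings of $\bu$ with fixed basis vectors are equicontinuous in time. Along a subsequence $N\to\infty$, therefore, $\bu$ converges strongly in $L^2$ and $\nabla\bd$ converges strongly in $L^2_{\rm loc}$. In addition $(\bu,\bd)(t)$ converges weakly in $L^2\times W^{1,2}$ for every $t$. This is enough to pass to the limit in \eqref{mom} and \eqref{dir}, and the energy identity becomes an inequality valid for every $t$.

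The equation for $\teta$ is now linear, with bounded uniformly elliptic coefficients, a solenoidal drift and bounded data. By approximating the drift we obtain a bounded solution $\teta\ge\teta_*$ in $L^2W^{1,2}\cap C_tL^2$. Since $\teta\bu\in L^2$, we have $\dt\teta\in L^2(W^{1,2})^*$. So the chain rule applies and gives \eqref{renorm}, with $\min\{g,n\}$ in place of $g$.

Joining the intervals, we obtain $(\bu_n,\bd_n,\teta_n)$ on $(0,T)$. Since $|\bd_0|=1$,
\begin{equation}\label{en}
\io\Big(\frac12|\bu_n|^2+e_{1/n}(\bd_n)\Big)(t)+\int_0^t\!\!\io g_n\le E(0),\qquad \io\teta_n(t)\le\io\teta_0+\int_0^t\!\!\io g_n .
\end{equation}

\subsection{Passage to the limit as $n\to\infty$}

By \eqref{en} and the compactness arguments just used, along a subsequence $\bu_n\to\bu$ in $L^2(Q)$ and $\bd_n\to\bd$ in $C([0,T];L^2)$, with $|\bd|=1$. Moreover $\nabla\bu_n$, $\nabla\bd_n$ and $\bh_n$ converge weakly in $L^2(Q)$. Call the last limit $\bh$.

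\emph{Temperature.} We argue as in \cite[Section 4]{FRS}. Taking $H(\teta)=\teta^s$ with $0<s<1$ in \eqref{renorm} bounds $\nabla\teta_n^{s/2}$ in $L^2(Q)$. Interpolation with the bound in $L^\infty L^1$ then bounds $\teta_n$ in $L^q(Q)$ for $q<5/3$, $\nabla\teta_n$ in $L^p(Q)$ for $p<5/4$, and $\teta_n\bu_n$ in $L^r(Q)$ for $r<10/9$. Hence $\dt\teta_n$ is bounded in $L^1(0,T;(W^{1,11})^*)$. By the Aubin--Lions lemma, $\teta_n\to\teta$ in $L^1(Q)$ along a subsequence, and then also $\teta_n^-\to\teta$. We may therefore assume that the coefficients converge a.e.\ to $\tA(\teta,\bd)$ and $\tK(\teta,\bd)$.

The terms of \eqref{w3} that contain derivatives of $\psi$ converge, because $H'$ is bounded on $[\teta_*,\infty)$. For the remaining terms use $\min\{g_n,n\}\ge g_n1_{\{g_n\le n\}}$, and note that the indicator tends to $1$ in measure. These terms are then bounded below by non-negative quadratic forms in the weakly convergent fields $D\bu_n$, $\bh_n$ and $\nabla\teta_n$, with coefficients converging in measure. By Egorov's theorem such integrals are lower semicontinuous. This proves \eqref{w3}. Adding the two inequalities in \eqref{en} gives \eqref{w4}.

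\emph{Director.} Equation \eqref{dir} passes to the limit, and it implies $\bd\cdot\bh=0$. To identify $\bh$ we use Chen's device \cite{Ch}. For smooth $\psi\in\mathcal V$,
\[
\io\bh_n\cdot(\psi\times\bd_n)=-\sum_i\io\partial_i\bd_n\cdot(\partial_i\psi\times\bd_n).
\]
After integration against a function of time, both sides converge. So the same identity holds for $\bd$ and $\bh$, for a.a.\ $t$ and all $\psi\in\mathcal V$. The choice $\psi=\bd\times\zeta$ gives \eqref{w2}.

\emph{Momentum.} Theorem~\ref{t:stab} applies with $\bb_n=\bh_n+\tB(\bd_n)\nabla\bu_n$ and $\mathbb T_n=\tS_n-\tB(\bd_n)^*\bh_n$. It gives the convergence of the elastic force. The force is bounded in $L^2(0,T;L^1)$, so test functions that do not vanish at $t=0$ are allowed as well. All other terms in \eqref{w1} are products of a strongly and a weakly convergent factor. Thus $(\bu,\bd,\teta)$ is a weak solution.

\subsection{The Ericksen stress}

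By \eqref{stress}, $\mathcal D$ vanishes for the approximations. Hence Theorem~\ref{t:stab} and the weak convergence of $\nabla\bd_n$ give
\begin{equation}\label{D}
\mathcal D(\varphi)=-\lim_{n\to\infty}\iq\nabla(\bd_n-\bd)\odot\nabla(\bd_n-\bd):\nabla\varphi .
\end{equation}

\emph{Proof of (a).} We restart the solution whenever the defect becomes large, an idea used for the Euler system in \cite{FJL}. Let $\nu\in L^\infty(0,T)$ be a weak-$*$ limit point of $\|\nabla(\bd_n-\bd)(t)\|_2^2$. By \eqref{D} and \eqref{en},
\[
|\mathcal D(\varphi)|\le\int_0^T\nu(t)\,\|\nabla\varphi(t)\|_\infty\,dt,\qquad E(t)+\tfrac12\nu(t)\le E(0)\quad\text{for a.a.\ }t .
\]
Multiplying $\varphi$ by functions of time shows that the first bound holds separately on each subinterval.

Fix $\delta\in(0,1)$. If $\nu\le\delta$ a.e., stop. Otherwise choose $t_1$ with $\nu(t_1)>\delta$ and $|\{t<t_1:\nu(t)>\delta\}|\le\delta^2$. We may require that the energy inequalities hold at $t_1$, and that $t_1$ is a Lebesgue point of $t\mapsto(\bu,\bd,\teta)\in L^2\times W^{1,2}\times L^1$. Apply the whole construction on $(t_1,T)$ with the data $(\bu,\bd,\teta)(t_1)$. The two pieces join to a weak solution, since the boundary terms at $t_1$ cancel in the weak formulation. Repeat the procedure with the new piece.

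At each restart, $E$ lies at least $\delta/2$ below its value at the previous starting time. So there are at most $2E(0)/\delta$ restarts. As $\nu\le2E(0)$, the final solution satisfies
\[
|\mathcal D(\varphi)|\le\big(T\delta+4E(0)^2\delta\big)\|\nabla\varphi\|_{L^\infty(Q)} .
\]
Taking $\delta$ small proves (a).

\emph{Proof of (b).} Suppose $\bd_0\cdot\mathbf e\ge0$ for a unit vector $\mathbf e$. Since $\tB=0$, the maximum principle at the Galerkin level gives $\bd_n\cdot\mathbf e\ge0$. We use the following theorem of Lin and Wang \cite[Section 6]{LW}: if $\eps_n\to0$, and if maps $\bv_n$ on $\Omega$ satisfy $|\bv_n|\le1$ and $\bv_n\cdot\mathbf e\ge0$, with $\io e_{\eps_n}(\bv_n)$ and $\|\bh_{\eps_n}(\bv_n)\|_2$ bounded, then a subsequence converges strongly in $W^{1,2}_{\rm loc}(\Omega)$.

It follows that, for compact $K\subset\Omega$, every $L$ and a.a.\ $t$,
\[
1_{\{\|\bh_n(t)\|_2^2\le L\}}\,\|\nabla(\bd_n-\bd)(t)\|_{L^2(K)}\to0 .
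\]
The excluded times have measure at most $C/L$. By dominated convergence, $\nabla\bd_n\to\nabla\bd$ in $L^2((0,T)\times K)$, and \eqref{D} gives $\mathcal D=0$. Theorem~\ref{t:main} is proved.

\section{Weak-strong uniqueness}\label{s:ws}

We prove Theorem~\ref{t:ws} by the relative energy method; compare \cite{FN,La}. Tildes refer to the smooth solution. Put $\bv=\bu-\tilde\bu$, $\bz=\bd-\tilde\bd$ and
\begin{gather*}
Y=\io(|\bv|^2+|\bz|^2+|\nabla\bz|^2),\qquad Z=\io(|\nabla\bv|^2+|\bh-\tilde\bh|^2),\\
X=\tS:\nabla\tilde\bu+\tilde\tS:\nabla\bu+2\bh\cdot\tilde\bh,\qquad \ell=\log(\teta/\tilde\teta),\qquad \Psi=\teta-\tilde\teta-\tilde\teta\ell .
\end{gather*}
The temperature $\teta$ is bounded away from zero, and $\tilde\teta$ is bounded away from zero and infinity. Therefore
\begin{equation}\label{coef}
\ell^2+|\tA-\tilde\tA|^2+|\tK-\tilde\tK|^2+|\tA-\tilde\tA|\,|\teta-\tilde\teta|\le C(\Psi+|\bz|^2).
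\end{equation}

\emph{Mechanical part.} The field $\tilde\bu$ may be used in \eqref{w1}. Indeed, on a Lipschitz domain, solenoidal test fields are dense among the solenoidal fields in $W_0^{1,4}$, and this space embeds in $L^\infty$. Write $\bb(\bd,\bw)=\tB(\bd)\nabla\bw-\bw\cdot\nabla\bd$, so that $\dt\bd=\bh+\bb(\bd,\bu)$. The two momentum equations give
\[
-\frac d{dt}\io\bu\cdot\tilde\bu=\io\big(\tS:\nabla\tilde\bu+\tilde\tS:\nabla\bu-\bh\cdot\bb(\bd,\tilde\bu)-\tilde\bh\cdot\bb(\tilde\bd,\bu)-\bv\otimes\bv:\nabla\tilde\bu\big).
\]
Using \eqref{w2} with $\zeta=\dt\tilde\bd$, and $\bd\cdot\dt\bd=\tilde\bd\cdot\dt\tilde\bd=0$, we also get
\[
-\frac d{dt}\io\nabla\bd:\nabla\tilde\bd=\io\big(\tilde\bh\cdot\dt\bd+\bh\cdot\dt\tilde\bd+|\nabla\tilde\bd|^2\bz\cdot\dt\bd-|\nabla\bd|^2\bz\cdot\dt\tilde\bd\big).
\]
Add these identities, the energy identity of the smooth solution, and the derivative of $\frac12\io|\bz|^2$. With $\hat\bb(\bw)=\bb(\bd,\bw)-\bb(\tilde\bd,\bw)$, we obtain for a.a.\ $t$
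\begin{equation}\label{rel}
\tfrac12Y(t)=E(t)-E(0)+\int_0^t\!\!\io(X-\tilde g)+\int_0^t\mathcal R ,
\end{equation}
where
\begin{multline*}
\mathcal R=\io\Big(-\bv\otimes\bv:\nabla\tilde\bu+\tilde\bh\cdot\hat\bb(\bv)-(\bh-\tilde\bh)\cdot\hat\bb(\tilde\bu)\\
+(1+|\nabla\tilde\bd|^2)\,\bz\cdot\dt\bz+(|\nabla\tilde\bd|^2-|\nabla\bd|^2)\,\bz\cdot\dt\tilde\bd\Big).
\end{multline*}
We have $|\hat\bb(\bw)|\le C(|\bz||\nabla\bw|+|\bw||\nabla\bz|)$, $\dt\bz=\bh-\tilde\bh+\hat\bb(\bu)+\bb(\tilde\bd,\bv)$ and $|\bz|\le2$. Hence $|\mathcal R|\le C(Y+\sqrt{YZ})$. Moreover
\[
g+\tilde g-X=\tA D\bv:D\bv+|\bh-\tilde\bh|^2+(\tA-\tilde\tA)D\tilde\bu:D\bv .
\]
Insert \eqref{LH} in \eqref{rel}. The inequalities of Korn and Young, together with \eqref{coef}, give
\begin{equation}\label{Z}
\int_0^tZ\le C\int_0^t\Big(Y+\io\Psi\Big).
\end{equation}

\emph{Thermal part.} Use \eqref{w3} with $H=\log$ and $\psi=\tilde\teta$, cut off at time $t$. In particular $\nabla\ell\in L^2$. Combine the result with \eqref{w4} and with the smooth heat equation multiplied by $\ell$. With $s=\teta/\tilde\teta$, this yields
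\[
\io\Psi(t)\le E(0)-E(t)-\int_0^t\!\!\io\Big(\frac gs+\ell\tilde g+\ell\,\bv\cdot\nabla\tilde\teta+\tilde\teta\,\tK\nabla\ell\cdot\nabla\ell+(\tK-\tilde\tK)\nabla\tilde\teta\cdot\nabla\ell\Big).
\]
Add \eqref{rel}, so that $E(t)-E(0)$ cancels. We have $1+\ell=s-\Psi/\tilde\teta$. Completing squares,
\[
\frac gs+s\tilde g-X\ge(\tA-\tilde\tA)D\tilde\bu:(D\bu-sD\tilde\bu)\ge-C|\tA-\tilde\tA|\big(|\nabla\bv|+|\teta-\tilde\teta|\big).
\]
By Young's inequality, \eqref{coef} and \eqref{Z}, we conclude that
\[
Y(t)+\io\Psi(t)\le C\int_0^t\Big(Y+Z+\io\Psi\Big)\le C\int_0^t\Big(Y+\io\Psi\Big).
\]
Gronwall's lemma gives $Y=0$ and $\Psi=0$, which proves Theorem~\ref{t:ws}.

\end{document}
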